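\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\HH}{\mathbb H}\newcommand{\F}{\mathbb F}
\newcommand{\CP}{\mathbb{CP}}\newcommand{\HP}{\mathbb{HP}}
\newcommand{\Riem}{\operatorname{Riem}^+}\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Emb}{\operatorname{Emb}}\newcommand{\ind}{\operatorname{inddiff}}
\newcommand{\ch}{\operatorname{ch}}\newcommand{\Pin}{\operatorname{Pin}}
\newcommand{\KO}{\widetilde{KO}{}}\newcommand{\hq}{/\!\!/}

\begin{document}

\title[The image of the index difference]{The image of the index difference on the space of metrics of positive scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

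\begin{abstract}
Let $M$ be a closed spin manifold of positive scalar curvature. We prove that every real $K$-theory class on every finite complex is the index difference of a family of positive scalar curvature metrics on $M$ if and only if $\dim M\ge5$. In these dimensions the index difference is therefore split surjective on all higher homotopy groups and all homology groups. For $S^4$ it vanishes on all homotopy groups.

The proof includes a coprimality theorem for products of Bernoulli numbers which had been checked by computer in a finite range.
\end{abstract}

\maketitle

\section{Introduction and summary}

Let $M$ be a closed connected spin manifold of dimension $d$, let $\Riem(M)$ be its space of positive scalar curvature (psc) metrics, and let $g_0\in\Riem(M)$. The main tool for exploring this space is Hitchin's \emph{index difference} \cite{Hitchin}, a pointed map
\[
\ind\colon\Riem(M)\to\Omega^{\infty+d+1}KO .
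\]
It sends $\pi_k(\Riem(M),g_0)$ to $KO_{k+d+1}$. This group is $\Z$ if $4\mid k+d+1$, is $\Z/2$ if $k+d+1\equiv1,2\bmod 8$, and is zero otherwise.

Nontrivial values were found in \cite{Hitchin,GL,CS}. Hanke, Schick and Steimle \cite[Theorem 1.1]{HSS} produced elements of infinite order in $\pi_k$ when $4\mid k+d+1$ and $d$ is large compared to $k$. For spheres they showed that these survive in the observer moduli space. Botvinnik, Ebert and Randal-Williams \cite{BERW} proved that for $d\ge6$ the map on $\pi_k$ is nonzero whenever its target is, and Perlmutter's preprint \cite{Perl} extends this to $d=5$.

Less was known about the actual image. For $d=2n\ge6$, Theorems D and E of \cite{BERW} give surjectivity for $k<d$, and show that up to a power of $2$ the index of the image in $KO_{4m}$ divides
\[
A(m,n)=\gcd\{a_{m_1}\cdots a_{m_n}\mid m_i\ge0,\ \textstyle\sum m_i=m\}.
\]
Here $a_0=1$ and $a_j=(2^{2j-1}-1)\operatorname{Num}(|B_{2j}|/2j)$, with $B_{2j}$ the Bernoulli numbers. That paper reports a computer verification of $A(m,2)=1$ for $m\le45401$.

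Our main result gives integral surjectivity for all finite parameter spaces, in the optimal range of dimensions.

\begin{thm}\label{main}
The following are equivalent.
\begin{itemize}
\item[a)] $d\ge5$.
\item[b)] For every finite pointed CW complex $K$, every class in $\KO^{-d-1}(K)$ is the index difference of a pointed map $K\to\Riem(M)$.
\end{itemize}
\end{thm}

Write $\Diff_{x_0}(M)$ for the group of diffeomorphisms fixing a point $x_0$ and the tangent space there. The quotient $\Riem(M)/\Diff_{x_0}(M)$ is the \emph{observer moduli space}.

\begin{cor}\label{groups}
Let $d\ge5$.
\begin{itemize}
\item[a)] The map $\pi_k(\Riem(M),g_0)\to KO_{k+d+1}$ is surjective for all $k\ge0$ and split surjective for $k\ge1$. The index difference is also split surjective on all integral homology groups.
\item[b)] Let $M=S^d$, $k\ge1$ and $4\mid k+d+1$. Every element of $\pi_k(\Riem(M),g_0)$ with nonzero index difference has infinite order in the homotopy and homology groups of the observer moduli space.
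\end{itemize}
\end{cor}

So \cite[Theorem 1.1]{HSS} holds in all dimensions at least five, with elements whose index is a generator. In dimension four we prove the following.

\begin{thm}\label{four}
Let $d=4$.
\begin{itemize}
\item[a)] For each $k$ and all sufficiently large $r$, the index difference
\[
\pi_k\bigl(\Riem(M\#\,r(S^2\times S^2))\bigr)\to KO_{k+5}
\]
is surjective. The base point is the connected sum of $g_0$ with product metrics.
\item[b)] If $b_2(M)=0$, then $\pi_k(\Riem(M),g_0)\to KO_{k+5}$ is zero for all $k$.
\end{itemize}
\end{thm}

For $d\le3$ the space $\Riem(M)$ is contractible \cite{RS,BK}. Hence, for spheres, the index difference is onto on all homotopy groups if $d\ge5$ and zero on all of them if $d\le4$. In particular it vanishes on the nontrivial homotopy classes in $\Riem(S^4)$ recently found by Kang, Park and Taniguchi \cite{KPT}.

The existence statements rest on a result in stable homotopy theory. Let $MT=MT\mathrm{Spin}(4)$ be the Thom spectrum of the negative of the universal bundle over $B\mathrm{Spin}(4)$, and let $\lambda\colon MT\to\Sigma^{-4}KO$ be its Thom class.

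\begin{thm}\label{technical}
For every prime $p$, the map $\Omega_0^\infty MT\to BSp$ induced by $\lambda$ has a homotopy section after localization at $p$. Moreover, $A(m,2)=1$ for all $m\ge0$.
\end{thm}

Our strategy of combining an acyclic Pontryagin--Thom map with obstruction theory comes from \cite{BERW}. There it depends on the fact that adding a summand $S^n\times S^n$ does not change the homotopy type of $\Riem$, which the surgery theorem gives only for $n\ge3$. We work in dimension four, and replace this fact by a commutator argument with Wall's handle slides \cite{Wall}. The proof of Theorem \ref{technical} uses Adams operations in the manner of Madsen--Schlichtkrull \cite{MS}. Its arithmetic part adapts an idea from Harder's work on denominators of Eisenstein classes, see \cite{BS}: one passes to products of $p$-adic zeta values and bounds the index of irregularity. The obstructions in dimension four use Furuta's method \cite{Furuta,BF}; related constraints on families are due to Baraglia \cite{Baraglia}.

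We do not determine the image for a fixed $4$-manifold with $b_2>0$. We also leave open whether the index difference has a section over the whole infinite complex $\Omega^{\infty+d+1}KO$, and the question in \cite{HSS} about the full moduli space.

\section{The index difference and necks}\label{sec:index}

If $W$ is compact with boundary, $\Riem(W)$ denotes the psc metrics which near $\partial W$ are the product of an interval with a fixed psc metric. Metrics in one path component are called \emph{isotopic}. Let $g_{\rm tor}$ be a torpedo metric on $D^q$: it is rotationally symmetric, nonnegatively curved, a unit round cylinder near the boundary, and psc if $q\ge3$. We use Chernysh's form of the Gromov--Lawson surgery theorem.

\begin{thm}[{\cite[Theorems 1.2 and 1.6]{EF}}]\label{surgery}
Let $P\times D^q$ be embedded in the interior of $W$, where $q\ge3$ and $(P,g_P)$ is closed with nonnegative scalar curvature. Then the inclusion into $\Riem(W)$ of the subspace of metrics equal to $g_P+g_{\rm tor}$ on $P\times D^q$ is a weak equivalence.
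\end{thm}

We call the metrics in this subspace \emph{standard} on $P\times D^q$. In particular connected sums of oriented psc manifolds are well defined up to isotopy and diffeomorphism. Let $(N_r,h_r)$ be the connected sum of $r$ copies of $S^2\times S^2$ with the product of round metrics.

A \emph{neck of type $(N,h)$} in a psc manifold $M$ is an isometrically embedded cylinder $(N\times I,h+dt^2)$ which separates $M$, with $N$ closed. Necks can be made arbitrarily long by an isotopy. For a smooth path $h_t$ in $\Riem(N)$, the metric $h_{t/R}+dt^2$ is psc if $R$ is large, uniformly in compact families. This has two consequences. First, after an isotopy on $M$ we may replace $h$ by any isotopic metric. Second, a map $f\colon\Sigma K\to\Riem(N)$ based at $h$ gives a map $f^\sharp\colon K\to\Riem(M)$, by running slowly through the suspension coordinate along the neck.

We need three facts from \cite[Section 3]{BERW}.

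\begin{enumerate}
\item A bundle of closed spin $d$-manifolds over a finite complex $T$, with a fiberwise psc metric over a subcomplex $T_0$, has a natural relative index in $KO^{-d}(T,T_0)$. Its image in $KO^{-d}(T)$ is the family index, which the Atiyah--Singer theorem computes. The index difference of $f\colon K\to\Riem(M)$ is the relative index of the trivial bundle over the cone $(CK,K)$.
\item If a family is constant on one side of a neck, including the neck, then its index difference depends only on its restriction to the other side.
\item $\ind(f^\sharp)=\pm\ind(f)$ in $\KO^{-d-1}(K)=\KO^{-d}(\Sigma K)$. This is (2) together with \cite[Theorem 3.6.1]{BERW}, which is based on \cite{Ebert}.
\end{enumerate}

\begin{lem}\label{neck}
If $d\ge3$, then $g_0$ is isotopic to a metric with a neck of type $(S^{d-1},\mathrm{round})$. If $d=5$ and $r$ is a power of $2$, then $g_0$ is isotopic to a metric with a neck of type $(N_r,h_r)$.
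\end{lem}

\begin{proof}
Theorem \ref{surgery}, applied to a disc and to an embedded $S^2\times D^3$, gives the first claim and the case $r=1$ of the second. Since $S^2\times S^2$ has an orientation reversing isometry, it remains to turn a neck of type $(N,h)$ in $M^5$ into one of type $(N,h)\#(-N,h)$.

Make $h$ standard on a disc and stretch, so that $N=N^\circ\cup(S^3\times[-R,R])\cup D^4$, with $N^\circ$ attached at $-R$. Stretch the neck as well. Then $M$ contains $S^3\times[-R,R]^2$ with the product of the round and the Euclidean metric, and $R$ is as large as we like.

In the square $[-1,1]^2$ fix a U-shaped arc $U$ from $(-1,-\frac12)$ to $(-1,\frac12)$, horizontal near its ends. Fix a metric $q_1$ on the square, Euclidean near the boundary, in which $U$ has a product neighborhood. Let $q_s$ be the linear path from the Euclidean metric to $q_1$. For large $R$ all the metrics $g_{S^3}+R^2q_s$ are psc, so they define an isotopy on $M$. At its end the separating hypersurface
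\[
(N^\circ\times\{-R/2\})\cup(S^3\times U)\cup(N^\circ\times\{R/2\})
\]
has a product neighborhood and carries the connected sum metric.
\end{proof}

\section{Handle slides and metrics of positive scalar curvature}\label{sec:slides}

Give $S^4=(S^1\times D^3)\cup(D^2\times S^2)$ the metric which on each piece is the product of a round metric and a torpedo. Make it standard on two discs inside the second piece and remove these discs. The result is a psc cobordism $Z$ from $S^3$ to $S^3$ which contains a framed circle $S^1\times D^3$ with the standard metric. Surgery on this circle, that is, replacing it by the piece $D^2\times S^2$, gives a psc cobordism $W$. Capping off $W$ by torpedoes gives $S^2\times S^2$ with a metric isotopic to $h_1$. Put
\[
X_r=D^4\cup W_1\cup\dots\cup W_r,
\]
where the $W_i$ are copies of $W$. Then $X_r\cup D^4=(N_r,h_r)$. The group $H_2(X_r)$ has a hyperbolic basis $a_i,b_i$, where $b_i$ is the meridian sphere of the $i$-th surgery circle.

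Let $Y$ be a $4$-manifold with a base metric $h\in\Riem(Y)$. We write $\Pi(Y)$ for the collection of groups $\pi_n(\Riem(Y),h)$, $n\ge1$, and put
\[
G(Y)=\pi_1\bigl(\Riem(Y)\hq\Diff_\partial(Y),h\bigr),
\]
where $\hq$ denotes the homotopy quotient. An element of $G(Y)$ is represented by a diffeomorphism $\phi$ and a path from $h$ to $\phi_*h$. The group $G(Y)$ acts on $\Pi(Y)$, compatibly with gluing. Elements of $G$ and $\Pi$ supported on different pieces of a glued manifold commute with, or fix, each other.

The interchange of the factors of $S^2\times S^2$ is an isometry of $h_1$ and is isotopic to a diffeomorphism fixing two discs. By Theorem \ref{surgery} it yields an element $\tau_i\in G(W_i)$ which exchanges $a_i$ and $b_i$.

Let $G_\infty$, $\Pi_\infty$ and $\Gamma_\infty$ be the colimits of $G(X_r)$, $\Pi(X_r)$ and $\pi_0\Diff_\partial(X_r)$. Let $C\subset G_\infty$ be the kernel of the action on $\Pi_\infty$. The aim of this section is the following result.

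\begin{prop}\label{key}
The image of $C$ in $\Gamma_\infty$ contains the commutator subgroup.
\end{prop}

Let $c\colon\coprod S^1\times D^3\to Y$ be a framed link on which $h$ is standard, and let $Y_c$ be the result of surgery. Using metrics standard on $c$ and diffeomorphisms fixing $c$, we define $\Pi(Y,c)$ and $G(Y,c)$. There are equivariant maps
\[
(G(Y),\Pi(Y))\longleftarrow(G(Y,c),\Pi(Y,c))\longrightarrow(G(Y_c),\Pi(Y_c)),
\]
and $\Pi(Y,c)\cong\Pi(Y)$ by Theorem \ref{surgery}.

Let $L(Y,c)$ be the fundamental group at $c$ of the space of framed links in $Y$. Extend a loop $\ell$ of links to an ambient isotopy $\phi_t$. The path $(\phi_t)_*h$ can be deformed, relative to its ends and uniquely up to homotopy, into the metrics standard on $c$. Together with $\phi_1$ this defines the \emph{slide} $\sigma(\ell)\in G(Y,c)$. We use the same name for its image in $G(Y_c)$.

Equivalently, the space of framed links is, on the relevant components, the homotopy fiber of the map between the two homotopy quotients, and $\sigma$ is induced by the inclusion of this fiber. So $\sigma$ is a homomorphism with the following properties.

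\begin{itemize}
\item[(S1)] Slides map to $1\in G(Y)$, and hence act trivially on $\Pi(Y,c)$.
\item[(S2)] If $\gamma\in G(Y,c)$ has underlying diffeomorphism $\phi$, then $\gamma\sigma(\ell)\gamma^{-1}=\sigma(\phi\circ\ell)$.
\item[(S3)] Slides are compatible with gluing, and with surgery on components of the link which do not move.
\end{itemize}

In an even lattice, an isotropic vector $u$ and a vector $x\perp u$ define the isometry
\[
E(u,x)\colon v\mapsto v+(v\cdot u)x-(v\cdot x)u-\tfrac12(x\cdot x)(v\cdot u)u .
\]
It is additive in $x$, and $\phi E(u,x)\phi^{-1}=E(\phi u,\phi x)$ for every isometry $\phi$.

\begin{lem}\label{loops}
Let $Y$ be simply connected and spin, and let $c$ be a single framed circle. The homomorphism $\omega\colon L(Y,c)\to H_2(Y)$, given by the torus swept out by a loop, is onto. Its kernel consists of loops which only rotate the framing. If $c$ is the circle of a copy $Z_i\subset Y$ of $Z$, then $\sigma(\ell)$ acts on $H_2(Y_c)$ as $E(b_i,\omega(\ell))$, for a suitable sign convention.
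\end{lem}

\begin{proof}
For unframed circles, $\pi_1\Emb(S^1,Y)\to H_2(Y)$ is an isomorphism \cite[Section 2.1]{Kos}. Forgetting the framing is a fibration with fiber $\operatorname{Map}(S^1,O(3))$. As $Y$ is spin, a framing carried around a loop returns to its homotopy class. This proves the first two claims.

The last one is Wall's computation \cite{Wall}. The slide fixes $b_i$, induces the identity on $b_i^\perp/b_i=H_2(Y)$, and sends $a_i$ to $a_i+\omega(\ell)$ modulo $b_i$. These properties determine the isometry.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
\emph{Step 1.} Fix $r\ge2$. Let $C_r\subset G(X_{r+1})$ be the subgroup fixing the image of $\Pi(X_r)$ pointwise. It is normalized by $G(X_r)$. Consider
\[
Y=D^4\cup Z_1\cup W_2\cup\dots\cup W_r\cup Z_{r+1}
\]
with its circles $c\subset Z_1$ and $c'\subset Z_{r+1}$, and put $Y'=Y_{c'}$. Thus $Y_c=X_r\cup Z_{r+1}$ and $Y'_c=X_{r+1}$. The group $C_r$ contains $\tau_{r+1}$, and by (S1) it contains all slides of $c'$ in $Y_c$. Let $L'\subset L(Y',c)$ be the subgroup of loops whose slides lie in $C_r$. We claim that
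\[
\omega(L')=H_2(Y').
\]

By Lemma \ref{loops} there is a loop $\ell$ of $c$ in the complement of $c'$ in $Y$ which sweeps out the meridian of $c'$. This meridian is nullhomologous in $Y$. After correcting $\ell$ by a rotation of the framing, we may therefore assume that $\ell$ is trivial in $L(Y,c)$. Forgetting the second component of a link is a fibration. So the loop $(\ell,c')$ of two-component links is homotopic to a loop $(c,\ell')$ in which only $c'$ moves. By (S3) we have $\sigma(\ell)=\sigma(\ell')$ in $G(X_{r+1})$. Hence $\ell\in L'$ and $b_{r+1}\in\omega(L')$.

By (S2), the subgroup $\omega(L')$ is invariant under all elements of $G(Y',c)$ which map into $C_r$. Among these are $\tau_{r+1}$ and the slides of $c'$ within $W_2\cup\dots\cup W_r\cup Z_{r+1}$. The first gives $a_{r+1}\in\omega(L')$. The others send $a_{r+1}$ to $a_{r+1}+x$ modulo $b_{r+1}$, with $x\in H_2(W_2\cup\dots\cup W_r)$ arbitrary. The claim follows.

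\emph{Step 2.} Fix, independently of $r$, a loop $\ell_0$ of $c$ in $D^4\cup Z_1\cup W_2$ with $\omega(\ell_0)=b_2$. Put
\[
\varepsilon=\tau_2\,\sigma(\ell_0)\,\tau_2^{-1}\sigma(\ell_0)^{-1}\in G(X_2).
\]
For each $r\ge2$, Step 1 and Lemma \ref{loops} give a rotation $z$ of the framing with $\sigma(\ell_0)\sigma(z)\in C_r$. The element $\sigma(z)$ is supported in $W_1$, so it commutes with $\tau_2$. Therefore $\varepsilon$ is also the commutator of $\tau_2$ with $\sigma(\ell_0)\sigma(z)$. Since $\tau_2$ normalizes $C_r$, we get $\varepsilon\in C_r$. This holds for all $r$, so $\varepsilon\in C$. On homology $\varepsilon$ acts as $E(b_1,a_2-b_2)$.

\emph{Step 3.} Let $O_\infty$ be the colimit of the isometry groups of $H_2(X_r)$. Its commutator subgroup is generated by the elementary isometries $E(u,v)$, where $u,v$ are basis vectors from different hyperbolic summands. This is the Whitehead lemma for orthogonal groups \cite[Section 5.4]{HO}. By Lemma \ref{loops}, the slides and the $\tau_i$ show that all $E(u,v)$ come from $G_\infty$. So they normalize the image $N$ of $C$ in $O_\infty$.

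Conjugating $E(b_1,a_2-b_2)\in N$ by $E(b_2,a_3)$ shows that $E(b_1,a_3)\in N$. Next let $u,v,w$ be basis vectors from three different summands, and let $v^*$ be the partner of $v$. Conjugation by $E(v^*,w)$ takes $E(u,v)$ to $E(u,v+w)$. Thus $E(u,v)\in N$ implies $E(u,w)\in N$. Since $E(v,u)=E(u,v)^{-1}$, all elementary isometries lie in $N$. Hence $N\supset[O_\infty,O_\infty]$.

\emph{Step 4.} It remains to see that $\Gamma_\infty\to O_\infty$ is injective. A diffeomorphism of $N_r$ acting trivially on homology becomes isotopic to the identity after connected sum with enough copies of $S^2\times S^2$, by Kreck and Quinn \cite{Kreck,Quinn,GGHKP}. The kernel of $\pi_0\Diff_\partial(X_r)\to\pi_0\Diff(N_r)$ is generated by the Dehn twist along the boundary. This twist is trivial, because $N_r$ has a circle action with a fixed point whose tangent representation is $\C\oplus\R^2$.
\end{proof}

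\section{Families with prescribed index difference}\label{sec:families}

In this section we assume Theorem \ref{technical} and prove the existence statements.

Let $B_\infty$ and $E_\infty$ be the mapping telescopes of the spaces $B\Diff_\partial(X_r)$ and $\Riem(X_r)\hq\Diff_\partial(X_r)$. By Galatius and Randal-Williams \cite[Theorem 1.5]{GRW}, whose theorem includes dimension four, the Pontryagin--Thom map
\[
\alpha\colon B_\infty\to\Omega_0^\infty MT
\]
has an acyclic homotopy fiber $A$. The theorem applies because $X_r\to B\mathrm{Spin}(4)$ is $2$-connected and the space of spin structures on $X_r$ relative to the boundary is contractible. By the Atiyah--Singer theorem, $\lambda\circ\alpha$ is the family index of the capped off universal bundle. We take $A$ to be a CW complex.

\begin{lem}\label{lift}
The map $A\to B_\infty$ lifts to $E_\infty$, up to pointed homotopy.
\end{lem}

\begin{proof}
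Let $E'$ be the covering of the base component of $E_\infty$ with fundamental group $C$. Let $B'$ be the covering of $B_\infty$ belonging to the image of $C$ in $\Gamma_\infty$. Since $\pi_1(A)$ is perfect, $A$ lifts to $B'$ by Proposition \ref{key}.

The homotopy fiber $F'$ of $E'\to B'$ is a connected covering of the base component of the telescope of the spaces $\Riem(X_r)$. Hence $\pi_1(E')=C$ acts trivially on $\pi_n(F')$ for all $n\ge1$. So the Moore--Postnikov tower of $E'\to B'$ consists of principal fibrations. The obstructions to a lift lie in the groups $H^{n+1}(A;\pi_nF')$ with constant coefficients, and these vanish.
\end{proof}

\begin{prop}\label{stable}
Let $K$ be a finite pointed complex and $\xi\in\KO^{-5}(K)$. For all large $r$ there is a pointed map $K\to\Riem(X_r)$ whose extension to $N_r$ has index difference $\xi$.
\end{prop}

\begin{proof}
By Theorem \ref{technical}, the homomorphism
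\[
[\Sigma K,\Omega_0^\infty MT]_*\to\KO^{-4}(\Sigma K)=\KO^{-5}(K)
\]
is onto after localization at each prime, and hence onto. Choose a preimage $y$ of $\xi$. Its adjoint defines a map $j\colon K\to\Omega(\Omega_0^\infty MT)\to A$. As $A$ is acyclic, $\Sigma A$ is contractible. So $j$ factors through a finite subcomplex $A_1$ such that $\Sigma j\colon\Sigma K\to\Sigma A_1$ is nullhomotopic.

Let $T=A_1\cup_jCK$. By the definition of the homotopy fiber, $A_1\to B_\infty$ extends to a map $T\to B_\infty$ whose composite with $\alpha$ is homotopic to $T\to\Sigma K\xrightarrow{y}\Omega_0^\infty MT$, with the suspension coordinate suitably oriented. By compactness and Lemma \ref{lift}, for all large $r$ we obtain an $X_r$-bundle over $T$ with a fiberwise psc metric over $A_1$. Trivializing the bundle over the cone gives a pointed map $f\colon K\to\Riem(X_r)$.

By fact (1), $\ind(f)$ is the relative index of the capped off bundle in $KO^{-4}(T,A_1)=\KO^{-5}(K)$. Its image in $\KO^{-4}(T)$ is the family index, which is also the image of $\xi$. So $\ind(f)-\xi$ lies in the image of $j^*\colon\KO^{-5}(A_1)\to\KO^{-5}(K)$. This map is zero.
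\end{proof}

\begin{proof}[Proof of Theorem \ref{four} a)]
Apply Proposition \ref{stable} to $K=S^k$ and a generator of $KO_{k+5}$. Glue in $M\setminus D^4$ instead of a disc, and use fact (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, a) $\Rightarrow$ b)]
Statement b) depends only on the isotopy class of $g_0$. Let $d=5$ and $\xi\in\KO^{-6}(K)=\KO^{-5}(\Sigma K)$. By Proposition \ref{stable}, the class $\pm\xi$ is the index difference of a map $f\colon\Sigma K\to\Riem(N_r)$ based at $h_r$, where we may take $r$ to be a power of $2$. By Lemma \ref{neck} we may assume that $g_0$ has a neck of type $(N_r,h_r)$. By fact (3), for the right choice of sign, $f^\sharp$ has index difference $\xi$. For $d>5$ we argue in the same way by induction on $d$, using a neck of type $(S^{d-1},\mathrm{round})$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{groups}]
Each component of $\Omega^{\infty+d+1}KO$ has a CW model with finite skeleta. By Theorem \ref{main}, the inclusion of its $(k+1)$-skeleton lifts to $\Riem(M)$ up to homotopy. For components other than the base component we add a disjoint base point. These inclusions induce isomorphisms on $\pi_k$ and $H_k$, which proves a).

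For b) we use the argument of \cite[Section 4]{HSS}. Suppose that $c\colon S^k\to\Riem(S^d)$ has finite order in the homology of the observer moduli space. Then $n>0$ copies of $c$ bound a map from a stably framed manifold $B_0$ to this space. This gives a spin $S^d$-bundle over $B_0$ with a fiberwise psc metric, trivialized over $\partial B_0$. Cap off $B_0$ by $n$ discs and extend the bundle trivially. By fact (1), the $\hat A$-genus of the total space is a nonzero multiple of $\ind(c)$. But the total space of an oriented sphere bundle bounds a topological disc bundle, so its $\hat A$-genus vanishes \cite[Proposition 1.9]{HSS}. Hence $\ind(c)=0$.
\end{proof}

\section{Seiberg--Witten obstructions in dimension four}\label{sec:SW}

Let $d=4$ and $b=b_2^+(M)$. We identify $KO^{-4}$ with $KSp$. The group $\Pin(2)=S^1\cup jS^1\subset\HH$ acts on quaternionic vector spaces by scalar multiplication. It acts on $\widetilde\R=\R$ through $\Pin(2)/S^1=\{\pm1\}$.

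\begin{prop}\label{monopole}
Let $K$ be a finite pointed complex and $f\colon K\to\Riem(M)$ a pointed map. Then there are a quaternionic bundle $V\to\Sigma K$ with $[V]-[\HH^n]=\pm\ind(f)$ and a fiberwise $\Pin(2)$-map
\[
\Phi\colon S^{V\oplus\widetilde\R^m}\to S^{\HH^n\oplus\widetilde\R^{m+b}}
\]
which preserves $0$ and $\infty$. It is the standard inclusion over the base point and on the $S^1$-fixed sets.
\end{prop}

\begin{proof}
Extend $f$ to a family of metrics over the cone $CK$. Choose $\chi\colon CK\to[0,1]$ which vanishes on $K$ and equals $1$ wherever the metric is not psc. Over $CK$ consider the equivariant Seiberg--Witten map
\[
\ell+c\colon L^2_4(\operatorname{im}d^*\oplus S^+)\to L^2_3(\Lambda^+\oplus S^-),
\]
where $\operatorname{im}d^*$ denotes the coexact $1$-forms, $\ell=(d^+,D)$, and $c$ is quadratic and compact.

If $v$ is a zero of $\ell+\chi c$, then $\chi v$ solves the Seiberg--Witten equations. At psc metrics the Weitzenb\"ock formula shows that $\ell$ is injective and that $0$ is the only solution, so $v=0$. Elsewhere $\chi=1$, and the zeros are bounded by the compactness theorem for these equations. So $\ell+\chi c$ has no zero on the sphere bundle of some large radius $R$.

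The target is the sum of the spinors, the image of $d^+$, and the space $H^+\cong\widetilde\R^b$ of self-dual harmonic forms. Trivialize these three bundles over $CK$. We now use finite dimensional approximation \cite{Furuta,BF}. There is a subspace $U=\HH^n\oplus\widetilde\R^m\oplus H^+$ transverse to $\ell$ such that $\ell+\chi\,\mathrm{pr}_Uc$ maps the sphere bundle of radius $R$ in $\ell^{-1}(U)=V\oplus\widetilde\R^m$ to $U\setminus0$. This gives a map between the bundles of rays.

Over $K$, and on the $S^1$-fixed sets, this map is induced by $\ell$. Over $K$ the operator $\ell$ also identifies $V$ with $\HH^n$. So $V$ and the map descend to $CK/K\simeq\Sigma K$, and $[V]-[\HH^n]$ is the relative index. Let $\Phi$ be the fiberwise unreduced suspension.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, b) $\Rightarrow$ a)]
For $d\le3$ the space $\Riem(M)$ is contractible, so let $d=4$. Put $e=\lceil b/2\rceil$. After suspending $\Phi$ and enlarging its target, the real summands are $\widetilde\R^{2m'}$ and $\widetilde\R^{2m'+2e}$. Restrict to $\Z/4=\langle j\rangle$ and use $j$ as the complex structure on $V$ and $\HH^n$. Then all bundles are complex, and $j$ acts by $i$ on the quaternionic summands and by $-1$ on the real ones.

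In equivariant $K$-theory, $\Phi$ pulls back the Thom class to a multiple of the Thom class. We restrict this equation to the zero section and take traces at $j$. This gives
\[
2^{m'+e}(1-i)^{2n}=\delta\cdot2^{m'}\lambda_{-i}(V)\quad\text{for some }\delta\in K^0(\Sigma K)\otimes\Z[i],
\]
where $\lambda_s=\sum s^k\Lambda^k$. So the class $2^e\lambda_{-i}(\HH^n-V)\in K^0(\Sigma K)\otimes\Q(i)$ is integral.

Now take $K=S^1\wedge\CP^N_+$. Let $L$ be the tautological line bundle, $y=L-1$, and let $\beta\in\widetilde K(S^2)$ be the Bott class. Then $\widetilde K^0(\Sigma K)=\beta\cdot\Z[y]/(y^{N+1})$. The quaternionic class $\xi=(\beta L)\otimes_\C\HH$ has underlying complex class $\beta(L-L^{-1})$. From $\lambda_s(\beta L)=1+\beta sL/(1+sL)$ we obtain
\[
\lambda_{-i}(\pm\xi)=1\pm\beta\,\frac{L^2-1}{L^2+1}
=1\pm\beta\Bigl(1-\frac{1-y+y^2/2}{1+y^4/4}\Bigr).
\]
For $\nu\ge1$ the coefficient of $\beta y^{4\nu}$ is $\pm4^{-\nu}$. If $2\nu>e$ and $N=4\nu$, then $\xi$ is therefore not an index difference.
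\end{proof}

\begin{proof}[Proof of Theorem \ref{four} b)]
Apply Proposition \ref{monopole} with $K=S^k$ and $b=0$, and put $\xi=[V]-[\HH^n]\in\widetilde{KSp}(S^{k+1})$. The map $\Phi$ has degree one on each fiber.

Suppose that this group is $\Z$. In $S^1$-equivariant Borel cohomology, $\Phi$ pulls back the Thom class to the Thom class. Restricting to the fixed sets, where $\Phi$ is the identity, gives $\sum c_i(V)t^{2n-i}=t^{2n}$, where $t$ generates $H^2(BS^1)$. So the Chern classes of $V$ vanish, and $\xi=0$.

Suppose that the group is $\Z/2$, so that $k+5\equiv1,2\bmod8$. Let $H$ be the quaternionic Hopf bundle over $S^4=S^7/Sp(1)$. Applying $S^7\times_{\Pin(2)}-$ to $\Phi$ shows that $J(\xi\otimes_\HH H)$ vanishes on $S^{k+1}\times S^7/\Pin(2)$. The bundle $S^7/\Pin(2)\to S^4$ has fiber $\mathbb{RP}^2$, of Euler characteristic $1$. By the transfer \cite{BG}, pullback along it is injective in every cohomology theory, in particular for stable spherical fibrations. So $J(\xi\otimes_\HH H)$ vanishes on $S^{k+1}\times S^4$. Hence $J(\xi\otimes_\HH(H-\HH))$ vanishes on $S^{k+5}$. Multiplication by $H-\HH$ is the Bott isomorphism, and $J$ is injective on $\KO(S^{k+5})$ in these degrees \cite{Adams}. So $\xi=0$.
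\end{proof}

\section{Proof of Theorem \ref{technical}}

We begin with the arithmetic. Let $p$ be an odd prime, let $h=(p-1)/2$, and let $q$ be an odd positive primitive root modulo $p^2$. Congruences are modulo $p$, and units are units of $\Z_{(p)}$. Put
\[
\varphi(x)=\frac1{2\sinh(x/2)}=\sum_{j\ge0}b_jx^{2j-1},\qquad
\tilde\varphi(x)=\varphi(x)-q\varphi(qx)=\sum_{j\ge1}\mu_j\frac{x^{2j-1}}{(2j-1)!},
\]
and $\mu_0=1$. Then $b_0=1$, and for $j\ge1$
\[
\mu_j=(1-q^{2j})(2j-1)!\,b_j=(1-q^{2j})(2^{1-2j}-1)\frac{B_{2j}}{2j}.
\]
By von Staudt's theorem, $\mu_j$ is $p$-integral, and it is a unit exactly if $p\nmid a_j$. In particular $\mu_1$ and $\mu_h$ are units.

\begin{prop}\label{bernoulli}
For every $m\ge0$ there are $i,j\ge0$ with $i+j=m$ such that $\mu_i\mu_j$ is a unit.
\end{prop}

All $a_j$ are odd, so this proves $A(m,2)=1$.

\begin{proof}
\emph{Step 1.} For $u\in\F_p$ let $\varphi_u(x)=\sum e^{-sx}$, summed over the positive $s\in\frac12+\Z$ with $s\equiv u$. This extends to a meromorphic function, and $\sum_u\varphi_u=\varphi$. Put
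\[
\tilde\varphi_u(x)=\varphi_u(x)-q\varphi_{u/q}(qx).
\]
Let $s_u$ be the least exponent in $\varphi_u$ and let $z=e^{-px}$. For some integer $n\ge0$ we have
\[
\tilde\varphi_u(x)=e^{-s_ux}G_u(z),\qquad G_u(z)=\frac1{1-z}-\frac{qz^n}{1-z^q}.
\]
The poles at $z=1$ cancel, and $G_u\in\Z_{(p)}[[z-1]]$. Put $\nu(u)=G_u(1)$. The derivatives of $\tilde\varphi_u$ at $0$ are then $p$-integral, and
\begin{equation}\label{moments}
\tilde\varphi_u^{(k)}(0)\equiv(-u)^k\nu(u),\qquad
\mu_j\equiv-\sum_{u\in\F_p}u^{2j-1}\nu(u)\quad(j\ge1).
\end{equation}
So for $j\ge1$ the residue of $\mu_j$ depends only on $j$ modulo $h$. It therefore suffices to treat $0\le m\le h$. The cases $m=0,1,h$ are clear. From now on $2\le m<h$, so that $p\ge7$.

\emph{Step 2.} We show that $\mu_j$ is a unit for more than half of the indices $j\in\{1,\dots,h\}$. If $\mu_j\equiv0$, then $j<h$, and $2^{2j-1}\equiv1$ or $p\mid B_{2j}$.

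The order $o$ of $2$ modulo $p$ exceeds $\log_2p$. So the first alternative holds for at most $h/o<h\log_p2$ indices. The number of indices satisfying the second is at most the $p$-adic valuation of the relative class number
\[
h^-=2p\prod_{\chi\text{ odd}}\bigl(-\tfrac12B_{1,\chi}\bigr),\qquad
B_{1,\chi}=\sum_{a=1}^{p-1}\chi(a)\Bigl(\frac ap-\frac12\Bigr);
\]
see \cite[Theorem 4.17, Corollary 5.15 and the proof of Theorem 5.16]{Wash}. By Parseval's identity, the mean of $|B_{1,\chi}|^2$ over the $h$ odd characters is $(p-1)(p-2)/6p<p/6$. The inequality of arithmetic and geometric means gives the classical bound $h^-<2p(p/24)^{h/2}$. Altogether the number of nonunits is less than
\[
\log_p\bigl(2p(p/24)^{h/2}\bigr)+h\log_p2=\frac h2+\log_p\bigl(2p\cdot6^{-h/2}\bigr).
\]
This is less than $h/2$ for $p\ge7$.

\emph{Step 3.} Suppose that the proposition fails for $m$. Since $m<h$, all coefficients of
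\[
F(x,y)=\sum_{i+j=m}b_ib_j\,x^{2i-1}y^{2j-1}
\]
then lie in $p\Z_{(p)}$. This is the homogeneous part of degree $2m-2$ of $\varphi(x)\varphi(y)$. For $a\in\F_p^\times$ put
\[
S_a(x,y)=\sum_{u\in\F_p}\varphi_u(x)\varphi_{au}(y).
\]
This is the sum of $e^{-sx-ty}$ over the points in the positive quadrant of
\[
\Lambda'=\{(s,t)\in(\tfrac12+\Z)^2\mid t\equiv as\}.
\]
The set $\Lambda'$ is a coset of the lattice $\Lambda=\{(s,t)\in\Z^2\mid t\equiv as\}$. We decompose the quadrant into cones which are unimodular for $\Lambda$.

Put $v_0=(p,0)$. Let $v_1=(s_1,\epsilon_0)\in\Lambda$, where $\epsilon_0=\pm1$ and $s_1$ is even with $0<s_1<p$. Define recursively
\[
v_{i+1}=(s_{i+1},t_{i+1})=\pm(v_{i-1}-2n_iv_i),\qquad 0\le s_{i+1}<s_i,
\]
for suitable signs and integers $n_i$. This is possible because $s_{i-1}$ and $s_i$ have different parity. Consecutive vectors form a basis of $\Lambda$, and both coordinates of their sum are odd. The process ends with $v_l=(0,p)$ for some $l\ge2$, and then $v_{l-1}=(1,t_{l-1})$ with $t_{l-1}\equiv a$.

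For each $i$ we have $\Lambda'=\frac12(v_i+v_{i+1})+\Lambda$. So $\Lambda'$ misses the rays through the $v_i$. If we identify $(s,t)$ with the linear form $sx+ty$, the sum over the points of $\Lambda'$ in the cone on $v_i,v_{i+1}$ is $\varphi(v_i)\varphi(v_{i+1})$. All $v_i$ lie in one open half plane, so these series have a common domain of convergence. Counted with the signs $\epsilon_i=\operatorname{sign}\det(v_i,v_{i+1})$, the cones add up to the quadrant. Hence
\[
S_a=\sum_{i=0}^{l-1}\epsilon_i\,\varphi(v_i)\varphi(v_{i+1}).
\]

Let $\mathcal O$ be the localization of $\Z[x,y]$ at the prime ideal $(p)$. For $0<i<l$ the form $v_i$ is invertible in $\mathcal O$, since $0<s_i<p$. The part of $S_a$ of degree $2m-2$ is $\sum\epsilon_iF(v_i,v_{i+1})$. Modulo $p\mathcal O$, only the two terms with denominators $v_0=px$ and $v_l=py$ survive. So this part is congruent to
\begin{equation}\label{polar}
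\frac{b_m}p\left(\frac{(a^{-1}x+y)^{2m-1}}x+\frac{(x+ay)^{2m-1}}y\right),
\end{equation}
where $b_m/p\in\Z_{(p)}$.

\emph{Step 4.} Consider the power series
\begin{multline*}
\sum_u\tilde\varphi_u(x)\tilde\varphi_{au}(y)\\
=S_a(x,y)-qS_{aq}(qx,y)-qS_{a/q}(x,qy)+q^2S_a(qx,qy).
\end{multline*}
In this combination the expressions \eqref{polar} cancel. For the first fraction, the first two summands cancel, as do the last two. For the second fraction, the first and third cancel, as do the second and fourth. So the part of degree $2m-2$ is a polynomial in $p\mathcal O$, and all its coefficients are divisible by $p$. By \eqref{moments}, the coefficient of $x^{2m-2}$ gives
\[
\sum_{u\in\F_p^\times}u^{2m-2}\nu(u)\nu(au)\equiv0\qquad\text{for all }a\in\F_p^\times .
\]
Multiply by $a^{2j-1}$ and sum over $a$. By \eqref{moments} again, $\mu_i\mu_j\equiv0$ for all $i,j\ge1$ with $i+j\equiv m$ modulo $h$. This contradicts Step 2, since a subset $S\subset\Z/h$ with more than $h/2$ elements meets $m-S$.
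\end{proof}

We turn to homotopy theory, where $p$ may be any prime. Let $X$ be $\CP^\infty$ or $\HP^\infty$, and let $V$ be its tautological line bundle, with Euler class $e$. We identify $H^*(X^{-V};\Q)$ with $e^{-1}\Q[e]$, so that $e^{-1}$ is the Thom class.

\begin{lem}\label{theta}
Let $\psi\colon X\to X$ satisfy $\psi^*e=qe$, where $q$ is an integer prime to $p$. Then there is a $p$-local stable map $\theta\colon X_+\to X^{-V}$ with
\[
\theta^*P(e)=P(e)-qP(qe)\qquad\text{for all }P\in e^{-1}\Q[e].
\]
\end{lem}

\begin{proof}
The sphere bundle $S(V)$ has contractible total space. So $\psi$ is covered by a fiberwise map of degree $q$, which is a $p$-local equivalence of spherical fibrations. Passing to their negatives gives a $p$-local self-map $\Psi$ of $X^{-V}$ with $\Psi^*e^j=q^je^j$ for $j\ge-1$. The map $1-q\Psi$ is null on the bottom cell $S(V)^{-V}$. So it factors through the cofiber of that cell, which is $\Sigma^\infty X_+$.
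\end{proof}

\begin{proof}[Proof of Theorem \ref{technical}]
It remains to construct the sections. Take $X=\HP^\infty$ if $p=2$, and $X=\CP^\infty$ if $p$ is odd. Let $x$ be a Chern root of $V$. For a stable map $F\colon X\to MT_{(p)}$ define numbers $v_n(F)$ by
\[
\ch(F^*\lambda)=\sum_n v_n(F)\,x^n/n! .
\]
We will find $F$ such that, for all even $n\ge2$, the number $v_n(F)$ is a unit if $p$ is odd and twice a unit if $p=2$.

This suffices, for the following reason. By Segal and Becker \cite{Segal,Becker}, the canonical maps $\Omega^\infty\Sigma^\infty\CP^\infty\to BU$ and $\Omega^\infty\Sigma^\infty\HP^\infty\to BSp$ have homotopy sections. They give a composite
\[
BSp\to\Omega^\infty\Sigma^\infty X\xrightarrow{\ \Omega^\infty F\ }\Omega_0^\infty MT_{(p)}\to BSp_{(p)},
\]
where for odd $p$ the first map passes through $BU$. The Chern character of the reduced tautological bundle is $\sum_{n>0} x^n/n!$ on $\CP^\infty$ and $\sum_{n>0\text{ even}}2x^n/n!$ on $\HP^\infty$. So the composite multiplies $\pi_{2n}$, for even $n$, by $v_n(F)$ or $v_n(F)/2$ respectively. The remaining homotopy groups of $BSp$ are generated by composition with $\eta$. Hence the composite is a $p$-local equivalence, and we obtain a section.

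In terms of the Chern roots $x,y$ of the universal bundle, $\ch(\lambda)=\pm\varphi(x)\varphi(y)$, where $(xy)^{-1}$ stands for the Thom class. We ignore the sign.

\emph{The case $p=2$.} Sullivan \cite{Sullivan} constructed a self-map of $\HP^\infty$ of degree $9$. Let $F$ be the composite of the associated map $\theta$ with the map $X^{-V}\to MT$ induced by $SU(2)\subset\mathrm{Spin}(4)$. Since $\varphi(x)^2=-\frac d{dx}(e^x-1)^{-1}$, we get
\[
\varphi(x)^2-9\varphi(3x)^2=\sum_{m\ge1}(3^{2m}-1)\frac{B_{2m}}{2m}\,\frac{x^{2m-2}}{(2m-2)!}.
\]
The $2$-adic valuation of $3^{2m}-1$ exceeds that of $2m$ by $2$, and $B_{2m}$ has valuation $-1$. So every $v_{2m-2}(F)$ is twice a unit.

\emph{The case of odd $p$.} Here $MT_{(p)}\simeq MTSO(4)_{(p)}$, so there is a Whitney sum map $X^{-V}\wedge X^{-V}\to MT_{(p)}$. Let $\psi^a\colon X\to X$ classify $V^{\otimes a}$. Let $\theta$ be the map associated with $\psi^q$, where $q$ is the primitive root chosen above. Then $\theta^*\varphi=\tilde\varphi$. We obtain two kinds of maps $X\to MT_{(p)}$.

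The composite of $(\psi^a,\mathrm{id})\colon X\to X\times X$ with $\theta\wedge\theta$ has Chern character $\tilde\varphi(ax)\tilde\varphi(x)$. For $n=2m-2$ it satisfies
\begin{equation}\label{values}
v_n=\sum_{i+j=m,\ i,j\ge1}\binom n{2i-1}\mu_i\mu_j\,a^{2i-1}.
\end{equation}
The multiplication $\CP^1\times X\to X$ gives a stable map $X_+\to S^{-2}\wedge X_+$ which induces $d/dx$ on cohomology. Follow it by the inclusion of the bottom cell $S^{-2}\to X^{-V}$ in the first factor and by $\theta$ in the second. The result has Chern character $\tilde\varphi'(x)$, so $v_n=\mu_m$.

Let $n$ be even with $2\le n\le p-1$. If $\mu_m$ is not a unit, then by Proposition \ref{bernoulli} the polynomial \eqref{values} in $a$ is nonzero modulo $p$. Its degree is less than $p$, so it has a unit value. In either case there is a map $F_n$ such that $v_n(F_n)$ is a unit.

For any $F$ and $n\ge1$, the residue of $v_n(F)$ depends only on $n$ modulo $p-1$. Indeed, on a finite skeleton the complexification of $F^*\lambda$ is a finite sum $\sum c_tV^{\otimes t}$ with $c_t\in\Z_{(p)}$, and then $v_n=\sum c_tt^n$. Now put
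\[
F=\sum_{\substack{2\le n\le p-1\\ n\text{ even}}}\ \sum_{a=1}^{p-1}a^{-n}\,F_n\circ\psi^a .
\]
If $n'\ge2$ is even and congruent to $n$ modulo $p-1$, then $v_{n'}(F)\equiv-v_n(F_n)$ modulo $p$. This is a unit, as required.
\end{proof}

\end{document}
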